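# Supersingular representations of GL₂(F) of excess Gelfand–Kirillov dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F\ne\mathbb Q_p$ be a finite extension of $\mathbb Q_p$. We show that $\mathrm{GL}_2(F)$ has absolutely irreducible admissible mod $p$ representations whose Gelfand–Kirillov dimension exceeds $[F:\mathbb Q_p]$, the dimension of the flag variety. This is the generic outcome of the Breuil–Paškūnas construction. For $p>2$ we deduce that $\mathrm{GL}_2(F)$ has an absolutely irreducible admissible unitary Banach representation with no infinitesimal character. We also disprove Emerton's conjecture that finitely generated admissible representations have finite length. Along the way we answer a question of Ardakov and Brown on two-sided ideals in Iwasawa algebras of simple $p$-adic Lie groups.

## 1. Introduction

### Background

Irreducible admissible mod $p$ representations of $p$-adic reductive groups are classified in terms of supersingular ones. This is due to Barthel–Livné for $\mathrm{GL}_2$ [BL], Herzig for $\mathrm{GL}_n$ [He], Ly for $\mathrm{GL}_2(D)$ and $\mathrm{GL}_3(D)$ [Ly], and Abe–Henniart–Herzig–Vignéras in general [AHHV]. As Ly stresses, this leaves the supersingular representations themselves untouched. They are known for $\mathrm{GL}_2(\mathbb Q_p)$ [Br]. For other $F$ they are not finitely presented [Sc, Wu], and the constructions of Paškūnas and Breuil–Paškūnas [Pa1, BP] involve infinitely many choices. A basic question is how large they are.

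Let $F/\mathbb Q_p$ have degree $d$, integers $\mathcal O$ and uniformizer $\varpi$. Representations are smooth, over a finite field $k$ of characteristic $p$, unless stated otherwise. Put $G=\mathrm{PGL}_2(F)$, and let $H_j\subset G$ be the image of $1+p^jM_2(\mathcal O)$ for $j\geq 1$. The *Gelfand–Kirillov dimension* of a nonzero admissible $\pi$ is the integer $\delta(\pi)$ with
$$\dim\pi^{H_j}\asymp p^{j\delta(\pi)}$$
[EP, §2]. Principal series have $\delta=d$. The bound $\delta\le d$ underlies much recent progress on the $p$-adic Langlands program. The best previous results are these.

* The bound holds for all irreducible admissible representations if $F=\mathbb Q_p$. It holds for generic Hecke eigenspaces in the cohomology of Shimura curves if $F$ is unramified [BHHMS1].
* For $p>2$, infinite-dimensional admissible representations of $G$ satisfying a Casimir annihilation condition have $\delta=d$ [Zh] and finite length [DLLM].
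* **Sorgdrager's theorem** [So]. If $p>2$, an admissible Banach representation of $\mathrm{GL}_2(F)$ whose locally $\mathbb Q_p$-analytic vectors have an infinitesimal character has Gelfand–Kirillov dimension at most $d$.

To my knowledge, no irreducible admissible representation of $\mathrm{GL}_2(F)$ with $\delta>d$ was known.

Two conjectures are closely related. Dospinescu and Schraen [DS] conjectured that absolutely irreducible admissible Banach representations have an infinitesimal character. This holds for unitary representations of $\mathrm{GL}_2(\mathbb Q_p)$ [Do, CDP]. Fu [Fu] gave a counterexample for the units of the quaternion algebra over $\mathbb Q_p$, a group that is compact modulo its centre. Emerton [Em, Conj. 2.3.7] conjectured that, given a central character, "finite length" is equivalent to "finitely generated and admissible". Le [Le] showed that irreducible representations need not be admissible. We address the opposite implication.

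### Results

Let $K=\mathrm{PGL}_2(\mathcal O)$, let $I$ be the upper Iwahori subgroup, and let $I_1$ be its pro-$p$ radical. Let $N=I\cup\Pi I$ be the normalizer of $I$, where $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$. Then $G=K*_IN$.

Call a representation $\Omega\neq0$ of $G$ *locally injective* if it is admissible and is injective as a smooth representation of $K$ and of $N$. Then $\delta(\Omega)=3d$. For $\alpha$ in the profinite group $\mathrm{Aut}_I(\Omega)$, let $\Omega_\alpha$ be the representation in which $K$ acts as before and $g\in N$ acts by $\alpha g\alpha^{-1}$. The supersingular representations of [Pa1, BP] are found inside such representations, and $\alpha$ is the choice made there.

**Theorem A.** *Let $F\ne\mathbb Q_p$, with $p$ arbitrary.*

1. *Let $\Omega$ be locally injective. For $\alpha$ in a dense $G_\delta$ subset of $\mathrm{Aut}_I(\Omega)$, every supersingular subrepresentation $\pi\subset\Omega_\alpha$ has $\delta(\pi)\ge d+1$.*
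2. *If $k$ contains the residue field of $F$, then $G$ has an absolutely irreducible admissible supersingular representation with $\delta\ge d+1$.*
3. *For every $n\ge2$, $\mathrm{GL}_n(F)$ has an irreducible admissible $\overline{\mathbb F}_p$-representation of Gelfand–Kirillov dimension greater than $dn(n-1)/2$.*

Here *supersingular* means irreducible, admissible, and having no subquotient in common with a principal series over $\bar k$.

**Theorem B.** *Let $p>2$ and $F\ne\mathbb Q_p$. Over some finite extension of $\mathbb Q_p$, the group $G$ has an absolutely topologically irreducible admissible unitary Banach representation whose locally analytic vectors have no infinitesimal character.*

**Theorem C.** *Let $F\ne\mathbb Q_p$. Every supersingular representation $\pi$ of $G$ with $\delta(\pi)\le d$ is a quotient of a finitely generated admissible representation of infinite length.*

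Such $\pi$ exist for $F$ unramified and $p$ large. Indeed, take a Hecke eigenspace attached to a generic irreducible local Galois representation [BHHMS1, BHHMS2], with central character a square, and twist. So Emerton's conjecture fails in this direction too.

**Theorem D.** *Let $\Gamma$ be a compact $p$-adic Lie group with simple Lie algebra and no nontrivial finite normal subgroup. For any field $k$ of characteristic $p$, every nonzero two-sided ideal of $k[[\Gamma]]$ has finite codimension.*

Ardakov and Brown [AB] asked whether these algebras have prime ideals that are neither zero nor maximal. Ardakov–Wei–Zhang [AWZ] settled this for uniform subgroups of $\mathrm{SL}_2(\mathbb Z_p)$ and excluded reflexive ideals for split semisimple groups.

I do not determine the exact dimension in Theorem A, which lies between $d+1$ and $3d$. The method does not treat $\mathrm{GL}_n(\mathbb Q_p)$.

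### Method

A finitely generated representation acquires new relations $C_n$ at each radius $n$ in the Bruhat–Tits tree. Perturbing $\alpha$ changes the value of these relations arbitrarily. Together with Theorem D, this forces the $C_n$ to have bounded level for generic $\alpha$ (§3).

If the $C_n$ have bounded level, the span of a half-tree is almost étale for Frobenius (§4). If moreover $\delta\le d$ and $d\ge2$, a Hartogs-type argument produces an ordinary vector (§5). A supersingular representation has no such vector.

The use of Frobenius on half-trees goes back to Colmez, Emerton, Hu [Hu] and Schraen [Sc].

We freely use the following standard facts. Iwasawa algebras of compact $p$-adic Lie groups are Noetherian, with closed ideals. Admissible representations are dual to finitely generated modules, so they satisfy the descending chain condition. Injective envelopes of admissible representations of compact groups are admissible. Restriction to open subgroups preserves injectivity.

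## 2. Proof of Theorem D

High $p$-th powers and restriction of measures are also the tools of [Ar]. The seminorm in Step 2 is the smoothing procedure of [BGR, §1.3].

Let $\Lambda=k[[\Gamma]]$, and let $J$ be a two-sided ideal of infinite codimension. We show that $J=0$. View $f\in\Lambda$ as a measure, and write $f_X$ for its restriction to a compact open set $X$. The kernel of $\mathrm{Ad}$ is finite and normal, hence trivial.

Choose an open normal uniform subgroup $H=\exp\mathfrak g$. Put $H(s)=\exp(p^s\mathfrak g)$ and $\mathfrak n=\ker(\Lambda\to k[\Gamma/H])$. We use these facts from [DDMS].

* If $h\in H(s)$, then $h-1\in\mathfrak n^{p^s}$ and $\mathrm{Ad}(h)\equiv1\pmod{p^s}$.
* If $x\equiv y\pmod{p^s\mathfrak g}$, then $\exp x\equiv\exp y\pmod{H(s)}$.
* $\exp(p^rx)\exp(p^ry)\equiv\exp(p^r(x+y))\pmod{H(2r)}$.
* $\mathrm{gr}_{\mathfrak n}\Lambda$ is finite over a commutative polynomial ring generated by symbols of elements $\exp(x)-1$ of degree one.

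**Step 1: a normed ring.** On $R=\Lambda/J$ put $|a|=2^{-n}$ for $a\in\mathfrak n^nR\setminus\mathfrak n^{n+1}R$, and $|0|=0$. On sequences $a=(a_r)_{r\ge0}$ in $R$ put
$$\|a\|=\limsup_r|a_r|^{1/p^r}\le1 .$$
This is an ultrametric submultiplicative seminorm. Let $\mathcal E$ be the ring of sequences modulo those of seminorm zero. Constant sequences give a ring map $\Lambda\to\mathcal E$.

For $x\in\mathfrak g$ let $\psi(x)=(\exp p^rx)_r\in\mathcal E$. The facts above give
$$\psi(x+y)=\psi(x)\psi(y),\qquad g\psi(x)g^{-1}=\psi(\mathrm{Ad}(g)x),\qquad\|\psi(p^sx)-1\|\le2^{-p^s}.$$
They also give, for all $f\in\Lambda$,
$$\Big\|f\psi(x)-\sum_{g\in\Gamma/H(s)}\psi(\mathrm{Ad}(g)x)\,f_{gH(s)}\Big\|\le2^{-p^s}.\tag{2.1}$$
Indeed, the $r$-th term lies in $\mathfrak n^{p^{r+s}}$ when $f$ is a group element, hence for all $f$ by linearity and continuity.

Let $\mathcal S\subset\mathcal E$ be the $\mathbb F_p$-span of $\psi(\mathfrak g)$, a commutative subring. The shift $\sigma(a)=(a_{r+1})_r$ is a ring endomorphism of $\mathcal E$ fixing the image of $\Lambda$. It satisfies $\|\sigma a\|=\|a\|^p$, and $\sigma(s)=s^p$ for $s\in\mathcal S$. So the norm is power-multiplicative on $\mathcal S$.

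Since $\mathrm{gr}\,R$ is infinite-dimensional, one of the polynomial generators is not nilpotent in it. The corresponding $x$ has $\|\psi(x)-1\|=1/2$.

**Step 2: a right ideal.** For $\tau\in\mathcal S$ with $0<\|\tau\|<1$, the set
$$\mathcal I(\tau)=\{f\in\Lambda:\|\tau f\|<\|\tau\|\}$$
is a proper right ideal containing $J$. Choose $\tau$ so that $\mathcal I=\mathcal I(\tau)$ is maximal among these.

For $h$ in some open subgroup $H'$ we have $\|h^{-1}\tau h-\tau\|<\|\tau\|$. Since $\|\tau hf\|=\|h^{-1}\tau hf\|$, it follows that $H'\mathcal I=\mathcal I$.

Define an ultrametric seminorm on $\mathcal E$ by the decreasing limit
$$\|a\|_\tau=\lim_n\|\tau^na\|/\|\tau\|^n .$$
For $s\in\mathcal S$ and $a,b\in\mathcal E$ we have
$$\|sa\|_\tau\le\|s\|_\tau\|a\|_\tau,\qquad\|ab\|_\tau\le\|a\|_\tau,\qquad\|\sigma a\|_\tau=\|a\|_\tau^p .$$
If $f\in\mathcal I$, then $\|f\|_\tau<1$ and $\sigma f=f$, so $\|f\|_\tau=0$.

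**Step 3: linear disjointness.** *If $f_1,\dots,f_n\in\Lambda$ are $\mathbb F_p$-linearly independent modulo $\mathcal I$, and $s_i\in\mathcal S$, then*
$$\Big\|\sum s_if_i\Big\|_\tau=\max\|s_i\|_\tau.\tag{2.2}$$

Let $n=1$ and suppose $\|sf\|_\tau<\|s\|_\tau$. For large $m$, the ideal $\mathcal I(\tau^ms)$ contains $f$. It also contains a given finite set of generators of $\mathcal I$, since these have seminorm zero. This contradicts maximality.

Now let $n>1$ and $a=\sum s_if_i$. Suppose $\|a\|_\tau<M$, where $M=\max\|s_i\|_\tau=\|s_1\|_\tau$. Put $\Delta_i=s_i^p-s_1^{p-1}s_i$. Then
$$\sigma a-s_1^{p-1}a=\sum_{i\ge2}\Delta_if_i,$$
so $\|\Delta_i\|_\tau<M^p$ by induction. For $c\in\mathbb F_p$ put $e_{i,c}=s_1^{p-1}-(s_i-cs_1)^{p-1}$. Then
$$\sum_ce_{i,c}=s_1^{p-1},\qquad(s_i-cs_1)e_{i,c}=-\Delta_i .$$
Put $\nu=1+(n-1)(p-1)$. By the first identity there are $c_2,\dots,c_n$ such that $e=\prod_{i\ge2}e_{i,c_i}$ satisfies $\|s_1e\|_\tau=M^\nu$. By the second identity, $ea$ differs from
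$$s_1e\Big(f_1+\sum_{i\ge2}c_if_i\Big)$$
by an element of seminorm less than $M^\nu$. The displayed element has seminorm $M^\nu$ by the case $n=1$. But $\|ea\|_\tau<M^\nu$, a contradiction.

**Step 4: conclusion.** The spectral radius of an element of a commutative Banach ring is attained at a bounded multiplicative seminorm [Be, Thm. 1.3.1]. So there are a complete valued field $\mathcal H$ and a ring map $\xi:\mathcal S\to\mathcal H$ with $|\xi(s)|\le\|s\|_\tau$ and $|\xi(\tau)|=\|\tau\|$. The character $\chi=\xi\psi:\mathfrak g\to\mathcal H^\times$ is continuous. It is nontrivial because $0<|\xi(\tau)|<1$.

Let $f\in\mathcal I$, let $\lambda:\Lambda/\mathcal I\to\mathbb F_p$ be $\mathbb F_p$-linear, and consider the measure $\mu(X)=\lambda(f_X)$. Since $\|f\psi(x)\|_\tau=0$, (2.1) and (2.2) give
$$\Big\|\sum_{g\in\Gamma/H(s)}\psi(\mathrm{Ad}(g)x)\,\mu(gH(s))\Big\|_\tau\le2^{-p^s}.$$
Therefore $\int_\Gamma\chi(\mathrm{Ad}(g)x)\,d\mu(g)=0$ for all $x\in\mathfrak g$.

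Let $Z=\{z\in\Gamma:\chi\circ\mathrm{Ad}(z)=\chi\}$. The integrands span a unital $\mathcal H$-algebra of continuous functions on $Z\backslash\Gamma$ that separates points. By Kaplansky's Stone–Weierstrass theorem [Ka], this algebra is dense. So $\mu(X)=0$ whenever $ZX=X$. As $\lambda$ was arbitrary, $f_X\in\mathcal I$ for such $X$.

The compact open sets $X$ with $f_X\in\mathcal I$ for all $f\in\mathcal I$ form a Boolean algebra $\mathcal B$. It contains the left $Z$-invariant sets and is stable under left translation by $H'$. So it separates the cosets of $Z_0=\bigcap_{h\in H'}hZh^{-1}$.

The Lie algebra of $Z_0$ is an ideal. Suppose it is everything. Then $Z$ is open, and $\chi$ is trivial on $\sum_{z\in Z}(\mathrm{Ad}(z)-1)\mathfrak g$. This sublattice is open, since its $\mathbb Q_p$-span contains $[\mathfrak g,\mathfrak g]$. As $\mathcal H^\times$ has no $p$-torsion, $\chi=1$, a contradiction.

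Hence $Z_0$ is finite. Being normalized by $H'$, it is centralized by an open subgroup, so $Z_0\subset\ker\mathrm{Ad}=1$. Thus $\mathcal B$ separates points, and so contains every compact open set.

If $0\ne f\in J$, some coset $X=gH(s)$ has $f(X)\ne0$. Then $g^{-1}f_X$ is a unit of the local ring $k[[H(s)]]$. But $f_X\in\mathcal I$, which is proper. Hence $J=0$. ∎

We use Theorem D through the following lemma. For $\Gamma\in\{K,N\}$, fix an open normal pro-$p$ subgroup $\Gamma_1$ and put $\mathfrak n=\ker(k[[\Gamma]]\to k[\Gamma/\Gamma_1])$.

**Lemma 2.1.** *Let $\Omega$ be locally injective, and let $\tau\subsetneq\Omega$ be a $\Gamma$-subrepresentation. There is $D$ with the following property. If $C$ is a finite-dimensional representation of $\Gamma$ and every $\Gamma$-map $C\to\Omega$ lands in $\tau$, then $\mathfrak n^DC=0$.*

*Proof.* The module $\Omega^\vee$ is finitely generated and projective. So there are $\mu\in\tau^\perp$ and a module map $\phi:\Omega^\vee\to k[[\Gamma]]$ with $a=\phi(\mu)\ne0$. For $c\in C^\vee$, the map $m\mapsto\phi(m)c$ kills $\tau^\perp$ by hypothesis. Hence $aC^\vee=0$.

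The Lie algebra $\mathfrak{sl}_2(F)$ is simple over $\mathbb Q_p$, and $\mathrm{Ad}$ is faithful on $G$, so Theorem D applies to $\Gamma$. The two-sided ideal generated by $a$ therefore contains some $\mathfrak n^D$. ∎

## 3. Generic subrepresentations have bounded relations

Put $K_n=K$ for $n$ even and $K_n=N$ for $n$ odd. Let $\pi$ be generated by a finite-dimensional $K$-stable subspace $W$. Define
$$B_0=W,\qquad B_{n+1}=k[K_{n+1}]B_n .$$
Then $\pi=\bigcup B_n$. For $n\ge1$, the *relations of radius $n$* form the $K_{n+1}$-representation
$$C_n=\ker\Big(\mathrm{Ind}_I^{K_{n+1}}(B_n/B_{n-1})\longrightarrow B_{n+1}/B_{n-1}\Big).$$
We say that $(\pi,W)$ has *bounded relations* if one open subgroup of $I$ acts trivially on all $C_n$.

**Proposition 3.1.** *Let $\Omega$ be locally injective. For $\alpha$ in a dense $G_\delta$ subset of $\mathrm{Aut}_I(\Omega)$, the following holds for every finite-dimensional $K$-stable $W\subset\Omega$. If $W$ generates a proper subrepresentation $\pi$ of $\Omega_\alpha$, then $(\pi,W)$ has bounded relations.*

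*Proof.* Let $\pi_\alpha(W)$ be the subrepresentation of $\Omega_\alpha$ generated by $W$. Each $B_n$ is a locally constant function of $\alpha$. Hence
$$\pi_{\alpha'}(W)\cap\Omega^{H_j}\supset\pi_\alpha(W)\cap\Omega^{H_j}\quad\text{for }\alpha'\text{ near }\alpha .$$
These intersections have bounded dimension, so they are locally constant on a dense open set. There are countably many pairs $(W,j)$. Take $\alpha$ in the intersection of all these open sets, which is dense by Baire's theorem. Rename $\Omega_\alpha$ as $\Omega$, so that $\alpha=1$.

Let $W$ generate $\pi\ne\Omega$, and fix $\Gamma\in\{K,N\}$. Let $D$ be given by Lemma 2.1 for $\tau=\pi$. Choose $j$ with $\Omega[\mathfrak n^{D+1}]\subset\Omega^{H_j}$, where brackets denote the vectors killed by an ideal. Choose $s\ge j$ such that every $\beta\in\mathrm{Aut}_I(\Omega)$ fixing $\Omega^{H_s}$ pointwise satisfies
$$\pi_\beta(W)\cap\Omega^{H_j}=\pi\cap\Omega^{H_j}.\tag{3.1}$$
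Let $n$ satisfy $K_{n+1}=\Gamma$ and be so large that $\pi\cap\Omega^{H_s}\subset B_{n-1}$. We claim that every $\Gamma$-map $\psi:C_n[\mathfrak n^{D+1}]\to\Omega$ lands in $\pi$.

By injectivity, $\psi$ extends to $\mathrm{Ind}_I^\Gamma(B_n/B_{n-1})$. The extension has the form $g\otimes b\mapsto g\phi(b)$ for an $I$-map $\phi:B_n/B_{n-1}\to\Omega$. Now $B_n/B_{n-1}$ embeds in $\Omega/(B_{n-1}+\Omega^{H_s})$. So $\phi$ extends to an $I$-endomorphism of $\Omega$ killing $B_{n-1}+\Omega^{H_s}$.

The map $\beta=1+\phi$ is injective because it is the identity on $\Omega^{H_s}$. It is bijective by admissibility.

Let $\Omega'$ be the representation in which $g\in\Gamma$ acts by $\beta^{-1}g\beta$, while the other vertex group acts as before. If $\Gamma=N$, then $\Omega'=\Omega_{\beta^{-1}}$. If $\Gamma=K$, then $\beta$ is an isomorphism $\Omega'\to\Omega_\beta$ fixing $W$ and $\Omega^{H_j}$ pointwise. In both cases (3.1) shows that the subrepresentation $\pi'\subset\Omega'$ generated by $W$ satisfies $\pi'\cap\Omega^{H_j}\subset\pi$.

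The spaces $B_0,\dots,B_n$ are unchanged in $\Omega'$, because $\beta$ fixes $B_{n-1}$ pointwise. Let $y=\sum g_i\otimes b_i\in C_n[\mathfrak n^{D+1}]$, with $b_i\in B_n$. Then $b=\sum g_ib_i$ lies in $B_{n-1}$, and $\psi(y)\in\Omega^{H_j}$. So $\pi'$ contains
$$\sum\beta^{-1}g_i\beta b_i=\beta^{-1}(b+\psi(y))=b+\psi(y).$$
Thus $\psi(y)\in\pi'\cap\Omega^{H_j}\subset\pi$, proving the claim.

By Lemma 2.1, $C_n[\mathfrak n^{D+1}]=C_n[\mathfrak n^D]$. As $\mathfrak n$ acts nilpotently on $C_n$, this gives $\mathfrak n^DC_n=0$. This holds for all large $n$ of each parity, and $k[[\Gamma]]/\mathfrak n^D$ is finite. So the relations are bounded. ∎

## 4. Consequences of bounded relations

Throughout §§4–5, $(\pi,W)$ has bounded relations. Fix $c\ge1$ such that $H_c$ acts trivially on $W$ and on all $C_n$. Put
$$t=\begin{pmatrix}p&0\\0&1\end{pmatrix},\qquad U_j=\begin{pmatrix}1&p^j\mathcal O\\0&1\end{pmatrix},\qquad q=p^d=[U_0:U_1].$$
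A $\mathbb Z_p$-basis $u_1,\dots,u_d$ of $U_0$ gives
$$A=k[[U_0]]=k[[x_1,\dots,x_d]],\qquad x_l=u_l-1,\qquad tx_lt^{-1}=x_l^p .$$
Let $\mathfrak m$ be the maximal ideal of $A$, and put $\mathfrak m^{[P]}=(x_1^P,\dots,x_d^P)$. Then $\mathfrak m^{dP}\subset\mathfrak m^{[P]}\subset\mathfrak m^P$. A vector is fixed by $U_j$ exactly when it is killed by $\mathfrak m^{[p^j]}$.

For a $U_0$-stable subspace $Q$ of a representation of $G$, put
$$\Phi^iQ=\mathrm{Ind}_{U_i}^{U_0}(t^iQ)=\bigoplus_{u\in U_0/U_i}u\otimes t^iQ .$$
For $j\ge i$ we have $(\Phi^iQ)^{U_j}=\Phi^i(Q^{U_{j-i}})$. Define
$$Q_n=\sum_{i=0}^nAt^iW\subset\pi,$$
and for $m\le n$ let $\theta_{m,n}:\Phi^{n-m}Q_m\to Q_n$ be the natural map.

**Lemma 4.1.** *There is a constant $c_1$ such that the kernel and cokernel of $\theta_{m,n}$ are killed by $\mathfrak m^\eta$ for every integer $\eta\ge c_1p^{n-m/2}$.*

*Proof.* **The tree.** Let $\mathcal T$ be the tree with even vertices $G/K$, odd vertices $G/N$ and edges $G/I$. It is the barycentric subdivision of the Bruhat–Tits tree. Let $o$ be the vertex $K$, and let $\ell$ be twice the ramification index of $F$. Then $\mathrm{dist}(o,t^io)=\ell i$.

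For $y=gK_\nu$ put $B_\nu(y)=gB_\nu$. If $z$ has the parity of $\nu+1$, then $B_{\nu+1}(z)=\sum_{y\sim z}B_\nu(y)$. The translate of $C_\nu$ to $z$ is
$$C_\nu(z)=\ker\Big(\bigoplus_{y\sim z}B_\nu(y)/B_{\nu-1}(z)\to B_{\nu+1}(z)/B_{\nu-1}(z)\Big).$$
If $\mathrm{dist}(o,go)\le\ell i$, then $g^{-1}H_{i+c}g\subset H_c$. Hence
$$H_{i+c}\text{ acts trivially on }B_{\ell i}(o)\supset Q_i,\text{ and on }C_\nu(z)\text{ if }\mathrm{dist}(o,z)\le\ell i.\tag{4.1}$$

**Approximations to $\pi$.** Let $V_\nu$ be the colimit over $\mathcal T$ of the inclusions $B_\nu(y)\subset B_{\nu+1}(z)$, where $y\sim z$ and $y$ has the parity of $\nu$. It is a representation of $G$ mapping onto $\pi$.

Since $\mathcal T$ is a tree and the transition maps are injective, the colimit $V_\nu(\mathcal T')$ over a subtree $\mathcal T'$ injects into $V_\nu$. If two subtrees cover $\mathcal T$ and meet in a single vertex, their colimits intersect in the space attached to that vertex.

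For $\nu\ge1$, both $V_\nu$ and $V_{\nu-1}$ are quotients of $\bigoplus_yB_\nu(y)$. The relations are, respectively, the sums over $z$ of
$$R(z)=\ker\Big(\bigoplus_{y\sim z}B_\nu(y)\to\pi\Big),\qquad R'(z)=\ker\Big(\bigoplus_{y\sim z}B_{\nu-1}(z)\to\pi\Big).$$
We have $R(z)/R'(z)=C_\nu(z)$. So there is a surjection $V_{\nu-1}\to V_\nu$.

For $\nu\le\ell n$, let $V_\nu^{(n)}$ be the colimit over the ball of radius $\ell n-\nu$ about $o$. For $\nu\geq 1$, both $V_{\nu-1}^{(n)}$ and $V_\nu^{(n)}$ are images of $\bigoplus B_\nu(y)$, summed over $y$ in that ball. By the injectivity just noted, the kernel of $V^{(n)}_{\nu-1}\to V^{(n)}_\nu$ is a quotient of $\bigoplus C_\nu(z)$, summed over $z$ in that ball. Also $V^{(n)}_{\ell n}=B_{\ell n}(o)$ injects into $\pi$.

By (4.1), for $h\le n$ the kernel of $V^{(n)}_{\ell h}\to\pi$ is therefore killed by $\mathfrak m^{\eta_1}$, where
$$\eta_1=\sum_{\nu=\ell h+1}^{\ell n}d\,p^{c+n-\lfloor\nu/\ell\rfloor}\le2\ell d\,p^{c+n-h}.\tag{4.2}$$

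**The estimate.** Put $i=n-m$, which we may assume positive. Put $h=\lceil m/2\rceil$ and $V=V_{\ell h}$. Define $\tilde Q_m\subset V$ by the same formula as $Q_m$.

The image of $\Phi^i\tilde Q_m\to V$ lies in $V^{(n)}_{\ell h}$. Let $\sum u\otimes t^ib_u$ be in the kernel of this map. The vector $ut^ib_u$ comes from the subtree of vertices whose path to $o$ passes through $ut^io$. These subtrees are disjoint for distinct $u\in U_0/U_i$. Hence $ut^ib_u\in B_{\ell h}(ut^io)$, that is, $b_u\in B_{\ell h}(o)$. By (4.1), the kernel of $\Phi^i\tilde Q_m\to V$ is fixed by $U_{i+h+c}$.

It follows that the kernel of $\Phi^i\tilde Q_m\to\pi$ is killed by $\mathfrak m^{\eta_1+dp^{i+h+c}}$. This kernel surjects onto $\ker\theta_{m,n}$. Both $n-h$ and $i+h$ are at most $n-m/2+1$, which gives the bound for the kernel.

The cokernel is a quotient of $Q_{i-1}$, which is fixed by $U_{i+c}$. ∎

**Lemma 4.2.**

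(a) *If $U_0$ acts nontrivially on $W$, then $\liminf_nq^{-n}\dim Q_n^{U_n}>0$.*

(b) *If $\pi$ is admissible and $\delta(\pi)\le d$, there is $C$ such that, for every $a\ge0$,*
$$\limsup_n\,q^{a-n}\dim Q_n^{U_{n-a}}\le C .$$

*Proof.* (a) Fix $m$ with $c_1p^{-m/2}\le1$. By Lemma 4.1, $\ker\theta_{m,n}$ is fixed by $U_n$, so it lies in $\Phi^{n-m}(Q_m^{U_m})$. Since $U_m$ acts nontrivially on $t^mW$, we have $Q_m^{U_m}\ne Q_m$. Hence $\dim Q_n\ge q^{n-m}$. As $U_{n+c}$ fixes $Q_n$, we get $\dim Q_n^{U_n}\ge q^{n-m-c}$.

(b) Fix $m\ge a$ with $c_1p^{-m/2}\le p^{-a}$. Let $n$ be large, and put $j=n-a$ and $i=n-m$.

Suppose $w=\theta_{m,n}(w')$ is fixed by $U_j$. Then $x_l^{p^j}w'\in\ker\theta_{m,n}$, so $x_l^{2p^j}w'=0$ for all $l$. Thus $w'$ is fixed by $U_{j+1}$. So $w=\sum ut^ib_u$, where $b_u\in Q_m$ and each $t^ib_u$ is fixed by $U_{j+1}$.

If $g\in H_{j+1}$ is lower triangular, then $t^{-i}gt^i\in H_{j+1}$, which fixes $Q_m$ for large $n$. By the Iwahori decomposition, $t^ib_u$ is fixed by $H_{j+1}$. As $H_{j+1}$ is normal in $K$, it fixes $w$.

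The cokernel of $\theta_{m,n}$ has dimension at most $\dim Q_{i-1}\le q^j\dim W$. Hence
$$\dim Q_n^{U_j}\le\dim\pi^{H_{j+1}}+q^j\dim W .$$
The right side is at most $Cq^j$, with $C$ independent of $a$. ∎

## 5. Producing an ordinary vector

Put $\mathbf x=x_1\cdots x_d$. For $j\ge i$, the trace $\mathrm{Tr}_j^i:\pi^{U_j}\to\pi^{U_i}$ is multiplication by $\mathbf x^{p^j-p^i}$. The Hecke operator $S=\mathrm{Tr}_1^0\circ t$ acts on $\pi^{U_0}$, and $S^i=\mathrm{Tr}_i^0\circ t^i$.

**Theorem 5.1.** *Let $d\ge2$. Suppose that $(\pi,W)$ has bounded relations, that $U_0$ acts nontrivially on $W$, and that $\pi$ is admissible with $\delta(\pi)\le d$. Then $\pi^{U_0}$ contains a finite-dimensional subspace $E\ne0$ with $SE=E$. In particular, $\pi$ is not supersingular.*

We first show that certain traces do not vanish. The proof is a length count in the style of Hilbert–Kunz theory.

**Lemma 5.2.** *Under these hypotheses there is $a\ge0$ such that, for every $b\ge a$,*
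$$\mathrm{Tr}_{n-a}^{n-b}\big(Q_n^{U_{n-a}}\big)\ne0\quad\text{for infinitely many }n .$$

*Proof.* Let $M_n$ be the linear dual of $Q_n$, with the transposed action of $A$. Then $M_n/\mathfrak m^{[p^j]}M_n$ is dual to $Q_n^{U_j}$. Write $P_a=p^{n-a}$.

Let $\mathfrak b\subset\mathfrak a$ be ideals of finite colength generated by monomials in $x_1^P,\dots,x_d^P$. Then
$$\dim\mathfrak aM_n/\mathfrak bM_n\le P^{-d}\dim(\mathfrak a/\mathfrak b)\cdot\dim M_n/\mathfrak m^{[P]}M_n .\tag{5.1}$$
To see this, pass from $\mathfrak b$ to $\mathfrak a$ by adjoining one such monomial $y$ at a time, with $y\mathfrak m^{[P]}$ contained in the preceding ideal.

Order $\mathbb N^d$ by total degree and then lexicographically. Let $A_{\ge s}$ and $A_{>s}$ be the corresponding monomial ideals, and put
$$r_n(s)=\dim A_{\ge s}M_n/A_{>s}M_n .$$
This quotient is spanned by $x^sM_n$. Multiplication by monomials therefore shows that $r_n$ is nonincreasing in each coordinate. Put $\Sigma_n(P)=\sum_{s\in[0,P)^d}r_n(s)$. Then
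$$\dim M_n/\mathfrak m^{[P]}M_n\ \le\ \Sigma_n(P)\ \le\ \dim M_n/\mathfrak m^{dP}M_n\ \le\ d^d\dim M_n/\mathfrak m^{[P]}M_n .$$
The last inequality is (5.1) with $\mathfrak a=A$ and $\mathfrak b=\mathfrak m^{[dP]}$.

By Lemma 4.2(b) there is $C'$ such that, for each $a$, we have $\Sigma_n(P_a)\le C'P_a^d$ for large $n$. In particular $r_n(P_a,\dots,P_a)\le C'$.

Pass to a subsequence of $n$ along which, for each $a$, the integer $r_n(P_a,\dots,P_a)$ is eventually constant. These constants are bounded and nondecreasing in $a$. So they equal a fixed integer $r$ for all $a\ge a_0$.

Let $a<b$. At points of $[0,P_a)^d$ with all coordinates at least $P_b$, we have $r_n\le r$. The remaining points are covered by at most $d(P_a/P_b)^{d-1}$ translates of $[0,P_b)^d$, each contributing at most $C'P_b^d$. Thus
$$\Sigma_n(P_a)\le(r+dC'p^{a-b})P_a^d$$
for large $n$. Letting $b\to\infty$ gives
$$\limsup_nP_a^{-d}\dim M_n/\mathfrak m^{[P_a]}M_n\le r\quad\text{for every }a\ge0.\tag{5.2}$$
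So $r>0$ by Lemma 4.2(a). On the other hand, $r_n(s)\ge r$ whenever $s$ has total degree less than $P_{a_0}$. Hence
$$\dim M_n/\mathfrak m^{P_{a_0}}M_n\ge rP_{a_0}^d/d!\,.\tag{5.3}$$

Choose $a$ with $p^{a-a_0}\ge d$. Suppose the conclusion fails for some $b\ge a$. Put
$$\mathfrak a=\mathfrak m^{[P_a]},\qquad\mathfrak a'=\mathfrak a+(\mathbf x^{P_a-P_b}).$$
By duality, $\mathfrak a'M_n=\mathfrak aM_n$ for large $n$. Note that $\dim\mathfrak a'/\mathfrak a=P_b^d$.

For $b'\ge b$ put $\mathfrak b=(\mathfrak m^{[P_{b'}]})^{P_{a_0}/P_{b'}}$. Then
$$\mathfrak b\subset\mathfrak m^{P_{a_0}}\subset\mathfrak a,\qquad\dim A/\mathfrak b\le(P_{a_0}+dP_{b'})^d/d!\,.$$
Apply (5.1) with $P=P_{b'}$ to $\mathfrak a'\subset A$ and to $\mathfrak b\subset\mathfrak a$. Add the results, divide by $p^{dn}$, and use (5.2) and (5.3). This gives
$$r\,\frac{p^{-da_0}}{d!}\le r\left(\frac{(p^{-a_0}+dp^{-b'})^d}{d!}-p^{-db}\right),$$
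which is false for large $b'$. ∎

*Proof of Theorem 5.1.* For $n\ge a$ define
$$E(n,a)=\mathrm{Tr}_{n-a}^0\big(Q_n^{U_{n-a}}\big)\subset\pi^{U_0}.$$
Clearly $E(n,a)\subset E(n,a+1)$ for $n>a$, and $E(n,a)\subset E(n+1,a+1)$.

Vectors with linearly independent traces generate a free $k[U_0/U_{n-a}]$-module. So Lemma 4.2(b) gives
$$\limsup_n\dim E(n,a)\le C\quad\text{for all }a.\tag{5.4}$$

**Descent.** Fix $a$. Let $m\ge a+2$ satisfy $c_1p^{-m/2}\le p^{-a-2}$, and let $n\ge m$. We claim that
$$\mathrm{Tr}_{n-a}^{n-m}\big(Q_n^{U_{n-a}}\big)\subset A\,t^{n-m}E(m,a+2).\tag{5.5}$$

Put $j=n-a$, $i=n-m$ and $\theta=\theta_{m,n}$. By Lemma 4.1, $\mathfrak m^{p^{j-2}}$ kills the kernel and cokernel of $\theta$.

Let $w\in Q_n^{U_j}$. Then $\mathrm{Tr}_j^{j-1}w=\theta(w_1)$ for some $w_1$, and $x_l^{p^{j-1}}w_1\in\ker\theta$ for each $l$. Put $w_2=\mathbf x^{p^{j-1}-p^{j-2}}w_1$. Then
$$x_l^{p^{j-2}}w_2=\Big(\prod_{l'\ne l}x_{l'}^{\,p^{j-1}-p^{j-2}}\Big)x_l^{p^{j-1}}w_1=0,$$
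because the product is nonempty. *This is the only use of $d\ge2$.*

So $w_2$ is fixed by $U_{j-2}$, and
$$\mathrm{Tr}_j^{j-2}w=\theta(w_2)\in A\,t^iQ_m^{U_{m-a-2}} .$$
Multiplying by $\mathbf x^{p^{j-2}-p^i}=t^i\mathbf x^{p^{m-a-2}-1}t^{-i}$ proves (5.5). Applying $\mathrm{Tr}_i^0$ to (5.5) gives
$$E(n,a)\subset S^{n-m}E(m,a+2).\tag{5.6}$$

**Stabilization.** By (5.4), the integer $\rho=\max_a\limsup_n\dim E(n,a)$ is defined. Say it is attained at $a_1$.

Take $a$ from Lemma 5.2 and apply that lemma with $b=m$. Then (5.5) shows that $E(m,a+2)\ne0$ for all large $m$. Hence $\rho>0$.

By (5.6) applied to $a_1$, we have $\dim E(m,a_1+2)\ge\rho$ for all large $m$. So for each $a\ge a_1+2$, we have $\dim E(m,a)=\rho$ for all large $m$.

Fix such an $a$. For large $m$, the inclusions
$$E(m,a)\subset E(m+1,a+1)\supset E(m+1,a),\qquad E(m,a)\subset E(m,a+2)$$
are equalities. Call the common space $E$. Taking $n=m+1$ in (5.6) gives $E\subset SE$, and hence $E=SE$.

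**The last assertion.** Let $T$ be the diagonal torus. The monoid $T^+=\{\mathrm{diag}(y,1):0\ne y\in\mathcal O\}$ acts on $\pi^{U_0}$ by commuting Hecke operators, with $t$ acting by $S$. The $T^+$-span $E'$ of $E$ is finite-dimensional, by smoothness and because $SE=E$.

The operator $S$ is surjective on $E'$, so $T^+$ acts invertibly on $E'$. Thus $E'$ is a $T$-subrepresentation of Emerton's ordinary part $\mathrm{Ord}_B\pi$, where $B$ is the upper Borel subgroup. The adjunction
$$\mathrm{Hom}_G(\mathrm{Ind}_{B^-}^GE',\pi)=\mathrm{Hom}_T(E',\mathrm{Ord}_B\pi)$$
[Em, Thm. 4.4.6] gives a nonzero map $\mathrm{Ind}_{B^-}^GE'\to\pi$. Over $\bar k$, its source is a successive extension of principal series. So $\pi$ is not supersingular. ∎

## 6. Proofs of Theorems A, B and C

If $\pi$ is supersingular, then $U_0$ acts nontrivially on it. Otherwise the image of $\mathrm{SL}_2(F)$ would act trivially, and the constituents of $\pi$ over $\bar k$ would be characters. So $\pi$ is generated by a finite-dimensional $K$-stable $W$ on which $U_0$ acts nontrivially. We always choose $W$ in this way.

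### Proof of Theorem A

(1) Take $\alpha$ as in Proposition 3.1. Suppose $\pi\subset\Omega_\alpha$ is supersingular with $\delta(\pi)\le d$. Then $\pi\ne\Omega_\alpha$, because $\delta(\Omega_\alpha)=3d$. So $(\pi,W)$ has bounded relations, contradicting Theorem 5.1.

(2) We follow the construction of [Pa1]. Write $\mathrm{Ind}_I^K\mathbf 1=\mathbf 1\oplus\mathrm{St}$, and let $\Omega$ be its injective envelope as a smooth $K$-representation.

The multiplicity $m_\chi$ of a character $\chi$ of $I$ in $\Omega^{I_1}$ is the number of Jordan–Hölder factors of $\mathrm{Ind}_I^K\chi$ isomorphic to $\mathbf 1$ or $\mathrm{St}$. Hence:

* $m_\chi=m_{\chi^{-1}}$, since the two inductions have the same factors.
* $m_\chi=0$ if $\chi$ has order two, since the induction is then a nontrivial twist of $\mathbf 1\oplus\mathrm{St}$.
* $\Omega^I$ has a basis $v,v'$ with $v\in\mathbf 1$ and $v'\in\mathrm{St}$.

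Conjugation by $\Pi$ inverts characters of $I$. So $\Omega^{I_1}\cong V\oplus V^\Pi$ for some $I$-representation $V$ containing $v$, with $v'$ corresponding to the copy of $v$ in $V^\Pi$. Let $\Omega_V$ be the injective envelope of $V$ over $I$. The isomorphism of socles extends to an $I$-isomorphism $\Omega\cong\mathrm{Ind}_I^N\Omega_V$. This makes $\Omega$ a locally injective representation of $G$ with $\Pi v=v'$.

Choose $\alpha$ as in (1), fixing $v$ and $v'$. This is possible because that condition is open. Let $\pi\subset\Omega_\alpha$ be generated by $v$.

Every nonzero subrepresentation of $\Omega_\alpha\otimes\bar k$ contains $\mathbf 1$ or $\mathrm{St}$. It therefore contains both $v$ and $v'$, and so contains $\pi\otimes\bar k$. In particular $\pi$ is absolutely irreducible.

The spherical Hecke operator sends $v$ to
$$\sum_{g\in K/I}g\Pi v=\sum_{g\in K/I}gv'\in\mathrm{St}^K=0 .$$
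So $\pi$ is supersingular by [BL], and (1) gives $\delta(\pi)\ge d+1$.

(3) Inflate $\pi\otimes\bar k$ to the Levi subgroup $\mathrm{GL}_2(F)\times(F^\times)^{n-2}$ and induce parabolically to $\mathrm{GL}_n(F)$. The result is admissible of finite length [He]. Counting invariants under principal congruence subgroups shows that its dimension is
$$\delta(\pi)+d\big(n(n-1)/2-1\big).$$
Some irreducible constituent has the same dimension. ∎

### Proof of Theorem B

Take $\pi\subset\Omega_\alpha$ as in the proof of A(2). We lift $\Omega_\alpha$ as in [Pa2]. Let $O$ be the ring of Witt vectors of $k$.

The dual $\Omega_\alpha^\vee$ lifts to a finitely generated projective $O[[K]]$-module, and also to a finitely generated projective $O[[N]]$-module. Both lifts are projective over $O[[I]]$. So the identity of $\Omega_\alpha^\vee$ lifts to an $O[[I]]$-isomorphism between them. This defines an action of $G=K*_IN$. By duality [ST] we obtain an admissible unitary Banach representation $\mathcal V$ whose unit ball reduces to $\Omega_\alpha$.

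Consider nonzero closed subrepresentations $\mathcal V'\subset\mathcal V\otimes L$, for finite extensions $L$ of $O[1/p]$. The reduction of the unit ball of $\mathcal V'$, extended to $\bar k$, is a nonzero subrepresentation of $\Omega_\alpha\otimes\bar k$. By the descending chain condition, choose $(L,\mathcal V')$ so that this reduction is minimal.

A proper closed subrepresentation has strictly smaller reduction. Hence $\mathcal V'$ is absolutely topologically irreducible.

Its reduction contains $\pi\otimes\bar k$. The Gelfand–Kirillov dimension of $\mathcal V'$ equals that of its reduction, so it is at least $d+1$. By Sorgdrager's theorem, $\mathcal V'$ has no infinitesimal character. ∎

### Proof of Theorem C

**A locally injective representation of infinite length.** Let $T\cong F^\times$ act by translation on the locally constant functions on $F^\times/\varpi^{\mathbb Z}$. The parabolic induction $\Sigma$ of this representation is admissible of infinite length.

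For large $r$, embed $\Sigma|_K$ in $C^\infty(K,k)^{2r}$ and $\Sigma|_N$ in $C^\infty(N,k)^{[K:I]r}$. The two targets are isomorphic over $I$. Each is the sum of an injective envelope of $\Sigma|_I$ and an injective complement, and the complements have isomorphic socles. So there is an $I$-isomorphism between the targets compatible with the two embeddings. Gluing along it gives a locally injective $\Omega\supset\Sigma$.

**A family of extensions.** Let $\mathcal X=\mathrm{Hom}_I(\pi,\Omega)^2$, a profinite vector space. For $\phi=(\phi_K,\phi_N)\in\mathcal X$, let $g\in\Gamma\in\{K,N\}$ act on $\Omega\oplus\pi$ by
$$g\cdot(\omega,b)=\big(g\omega+g\phi_\Gamma(b)-\phi_\Gamma(gb),\ gb\big).$$
The two actions agree on $I$, so they define an admissible representation of $G$. Let $M_\phi$ be its subrepresentation generated by $0\oplus W$. It is finitely generated and surjects onto $\pi$.

Suppose every $M_\phi$ has finite length. The subrepresentation $M_\phi\cap\Omega$ consists of the vectors $\sum g_i\cdot(0,w_i)$, where $\sum g_iw_i=0$ in $\pi$ and $w_i\in W$. Each such vector depends linearly and continuously on $\phi$. So for a subrepresentation $\tau\subset\Omega$, the set
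$$\mathcal X_\tau=\{\phi:M_\phi\cap\Omega\subset\tau\}$$
is a closed subgroup of $\mathcal X$.

The subrepresentations $\tau$ of finite length are countable in number, and the corresponding $\mathcal X_\tau$ cover $\mathcal X$. By Baire's theorem, one of them is open. For this $\tau$ we have $\tau\ne\Omega$. For large $n$, the group $\mathcal X_\tau$ contains every $\phi$ vanishing on $B_{n-1}$.

For such $n$, put $\Gamma=K_{n+1}$ and let $\psi:C_n\to\Omega$ be a $\Gamma$-map. By injectivity, $\psi$ is induced by $g\otimes b\mapsto g\phi_\Gamma(b)$ for some $I$-map $\phi_\Gamma:\pi/B_{n-1}\to\Omega$. Take the other component of $\phi$ to be zero. Then $M_\phi\supset0\oplus B_n$. For $y=\sum g_i\otimes b_i\in C_n$,
$$\sum g_i\cdot(0,b_i)=\Big(\psi(y),\ \sum g_ib_i\Big),\qquad\sum g_ib_i\in B_{n-1}.$$
Hence $\psi(y)\in M_\phi\cap\Omega\subset\tau$.

By Lemma 2.1, $(\pi,W)$ has bounded relations. This contradicts Theorem 5.1. So some $M_\phi$ has infinite length. ∎

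## References

[AB] K. Ardakov, K. A. Brown, *Ring-theoretic properties of Iwasawa algebras: a survey*, Doc. Math., Extra Vol. Coates (2006).

[AHHV] N. Abe, G. Henniart, F. Herzig, M.-F. Vignéras, *A classification of irreducible admissible mod p representations of p-adic reductive groups*, J. Amer. Math. Soc. 30 (2017).

[Ar] K. Ardakov, *Prime ideals in nilpotent Iwasawa algebras*, Invent. Math. 190 (2012).

[AWZ] K. Ardakov, F. Wei, J. J. Zhang, *Reflexive ideals in Iwasawa algebras*, Adv. Math. 218 (2008).

[Be] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.

[BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean analysis*, Springer, 1984.

[BHHMS1] C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, *Gelfand–Kirillov dimension and mod p cohomology for GL₂*, Invent. Math. 234 (2023).

[BHHMS2] The same authors, *Conjectures and results on modular representations of GLₙ(K) for a p-adic field K*, Mem. Amer. Math. Soc. 315 (2025).

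[BL] L. Barthel, R. Livné, *Irreducible modular representations of GL₂ of a local field*, Duke Math. J. 75 (1994).

[BP] C. Breuil, V. Paškūnas, *Towards a modulo p Langlands correspondence for GL₂*, Mem. Amer. Math. Soc. 216 (2012).

[Br] C. Breuil, *Sur quelques représentations modulaires et p-adiques de GL₂(Qₚ), I*, Compositio Math. 138 (2003).

[CDP] P. Colmez, G. Dospinescu, V. Paškūnas, *The p-adic local Langlands correspondence for GL₂(Qₚ)*, Camb. J. Math. 2 (2014).

[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-p groups*, 2nd ed., Cambridge, 1999.

[DLLM] A. Dotto, D. Le, B. V. Le Hung, S. Morra, *A note on finite length for GL₂*, arXiv:2611.20896.

[Do] G. Dospinescu, *Actions infinitésimales dans la correspondance de Langlands locale p-adique*, arXiv:1102.4788.

[DS] G. Dospinescu, B. Schraen, *Endomorphism algebras of admissible p-adic representations of p-adic Lie groups*, arXiv:1106.2446.

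[Em] M. Emerton, *Ordinary parts of admissible representations of p-adic reductive groups I*, Astérisque 331 (2010).

[EP] M. Emerton, V. Paškūnas, *On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras*, J. Éc. polytech. Math. 7 (2020).

[Fu] W. Fu, *Simple Iwasawa modules with large canonical dimension of quaternion algebra over Qₚ*, arXiv:2504.14490.

[He] F. Herzig, *The classification of irreducible admissible mod p representations of a p-adic GLₙ*, Invent. Math. 186 (2011).

[Hu] Y. Hu, *Diagrammes canoniques et représentations modulo p de GL₂(F)*, J. Inst. Math. Jussieu 11 (2012).

[Ka] I. Kaplansky, *The Weierstrass theorem in fields with valuations*, Proc. Amer. Math. Soc. 1 (1950).

[Le] D. Le, *On some nonadmissible smooth irreducible representations for GL₂*, Math. Res. Lett. 26 (2019).

[Ly] T. Ly, *Représentations modulo p de GL(m,D), D algèbre à division sur un corps local*, thesis, arXiv:1409.4686.

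[Pa1] V. Paškūnas, *Coefficient systems and supersingular representations of GL₂(F)*, Mém. Soc. Math. Fr. 99 (2004).

[Pa2] V. Paškūnas, *Admissible unitary completions of locally Qₚ-rational representations of GL₂(F)*, Represent. Theory 14 (2010).

[Sc] B. Schraen, *Sur la présentation des représentations supersingulières de GL₂(F)*, J. reine angew. Math. 704 (2015).

[So] R. Sorgdrager, *Gelfand–Kirillov bound for p-adic Banach representations with infinitesimal character for GL₂ and quaternion units*, arXiv:2602.08856.

[ST] P. Schneider, J. Teitelbaum, *Banach space representations and Iwasawa theory*, Israel J. Math. 127 (2002).

[Wu] Z. Wu, *A note on presentations of supersingular representations of GL₂(F)*, arXiv:1911.12030.

[Zh] J. Zhao, with an appendix by Y. Hu, *Ramified tori and Gelfand–Kirillov dimension of mod p representations*, arXiv:2611.04350.
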